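\documentclass[journal,onecolumn]{IEEEtran}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\bA}{\mathbf{A}}\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}\newcommand{\bD}{\mathbf{D}}
\newcommand{\bE}{\mathbf{E}}\newcommand{\bG}{\mathbf{G}}
\newcommand{\bL}{\mathbf{L}}\newcommand{\bS}{\mathbf{S}}
\newcommand{\bU}{\mathbf{U}}\newcommand{\bW}{\mathbf{W}}
\newcommand{\bX}{\mathbf{X}}\newcommand{\bY}{\mathbf{Y}}
\newcommand{\cost}{\mathcal{C}}
\newcommand{\Mul}{\mathsf{M}}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\DeclareMathOperator{\diag}{diag}

\title{Sparse Matrix Inversion to Any Accuracy in Nearly Quadratic
Arithmetic Time via Pipelined Shifted Solves}
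\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An $n\times n$ linear system with $m\geq n$ nonzero coefficients can be
solved in $O(nm)$ arithmetic operations. It has been open whether the entire
inverse can be obtained at about the same cost. Even for $m=O(n)$, the known
algorithms have an exponent above $2$ unless dense matrix multiplication has
exponent $2$. We settle the approximate form of this question over the real
and complex numbers. Our deterministic algorithm, Shifted Pipelined Inversion
(SPIN), computes the inverse to any prescribed accuracy with fewer than $4n$
matrix-vector products and $O(n^2\log n\log\log n)$ further operations. The
count depends on neither the accuracy nor the condition number. For
$m=\tilde O(n)$ it equals the size of the output up to logarithmic factors.

At the core of SPIN is an exact solver, valid over any field, for $n$ systems
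with distinct shifts and unrelated right-hand sides. It also gives the LDU,
Cholesky and QR factors to any accuracy in $\tilde O(nm)$ operations,
regardless of fill-in. For integer matrices it gives the rank profile matrix,
and hence persistence barcodes over $\mathbb{Q}$, \emph{exactly}, with
$\tilde O(nm)$ operations on numbers of polynomial length. All of these
bounds count exact arithmetic operations; we claim no improvement in bit
complexity. Within the class of linear schemes, we prove that both a nonzero
error and a high sensitivity to perturbations are unavoidable.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Many computations involve one nonsingular $n\times n$ matrix $\bA$ and a list
of right-hand sides $b_1,\dots,b_k$, and ask for all the solutions
$x_j=\bA^{-1}b_j$. Inversion is the case where $k=n$ and $b_j$ is the $j$-th
unit vector $e_j$. We are interested in matrices that are cheap to apply:
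throughout, a product of $\bA$ or $\bA^T$ with a vector costs $O(m)$
operations, where $m\geq n$. This covers every matrix with at most $m$
nonzero entries. We call $\bA$ sparse when $m=\tilde O(n)$, where $\tilde O$
hides factors polylogarithmic in $n$.

{\noindent\bf Background and Motivation:} For $k=1$, conjugate gradients
\cite{HS52} and Wiedemann's algorithm \cite{Wie86} finish after $O(n)$
products, i.e., in $O(nm)$ arithmetic operations. Repeating them for each
column of the inverse takes cubic time even for a sparse matrix. Elimination
does not profit from sparsity in the worst case either, since the triangular
factors can have $\Omega(n^2)$ nonzeros under every ordering \cite{LRT79}.
Dense methods \cite{BH74} take $n^{\omega+o(1)}$ operations, where
$\omega\leq 9/4$ \cite{OAI26} is the exponent of matrix multiplication. The
output, on the other hand, has only $n^2$ entries. The question is therefore
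whether $n$ sparse solves can be carried out for roughly the price of one.

{\bf Problem Formulation:} We charge unit cost for $+,-,\times,\div$, zero
tests and, over $\mathbb{R}$, comparisons. This is the model in which
conjugate gradients terminates in $n$ steps. Rounding to integers is not
available. Given $0<\epsilon\leq1$ and any upper bound $K$ on
$\norm{\bA^{-1}}$, we require vectors $\hat x_j$ such that
\begin{equation}
\norm{\hat x_j-\bA^{-1}b_j}\leq\epsilon\norm{\bA^{-1}b_j},
\qquad j=1,\dots,k.
\label{eq:goal}
\end{equation}
Here $\norm{\cdot}$ is the Euclidean or spectral norm, and $\norm{\cdot}_F$
will denote the Frobenius norm. The number of operations must be independent
of $\epsilon$ and $K$. This is the any-precision, or border, notion of
complexity. It is known that allowing such approximations does not lower the
exponent of dense matrix multiplication \cite{Bini80}. We write
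$\Mul(n)=n\log n\log\log n$, so that polynomials of degree $O(n)$ can be
multiplied in $O(\Mul(n))$ operations over any field \cite{CK91}, and we set
\[
\cost=nm+n\Mul(n)=\tilde O(nm).
\]

\noindent{\bf Related Work:} Eberly, Giesbrecht, Giorgi, Storjohann and
Villard \cite{EGGSV07} invert a sparse matrix over any field in an expected
$\tilde O(n^{3-1/(\omega-1)})$ operations by a block Krylov method; this
exponent is now $2.2$. Casacuberta and Kyng \cite{CK22} brought rectangular
matrix multiplication into the method and obtained $O(n^{2.2131})$ over finite
fields with the bounds available at the time. Substituting the current
rectangular bounds \cite{Uzn26} in their trade-off gives an exponent of about
$2.147$. Both algorithms are exact, and both have exponent $2$ only if
$\omega=2$. We know of no better bound for the approximate problem
\eqref{eq:goal}. A separate line of work \cite{PV21,Kel26} concerns the bit
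complexity of a single solve. For rank profile matrices \cite{DPS15} and
persistent homology \cite{MMS11}, the best published worst-case bounds known
to us are those of matrix multiplication. Faster algorithms exist when only a
few long bars are wanted \cite{ChK13,CK22}.

Several of our ingredients have precedents. Shifted systems with a
\emph{common} right-hand side can share one Krylov sequence \cite{Jeg96},
whereas unrelated right-hand sides have been treated by block methods
\cite{Soo16}. A family of shifted systems is a Sylvester equation, and the use
of an annihilating polynomial to solve such equations is classical
\cite{Jam68}. Running an unstable recursion from a wrong initial value and
correcting afterwards is the principle of marching algorithms \cite{BR77}.
Bini \cite{Bini84} inverts triangular Toeplitz matrices to any precision by
perturbing them. Munim and Ramamoorthy \cite{MR26} place a pipelined linear
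recursion between Vandermonde encoders and decoders with coalescing nodes, and
obtain an All-Reduce protocol whose error is arbitrarily small but never zero.
We use that device around the recursion \eqref{eq:recursion} below. Finally,
imposing constraints through large weights \cite{VL85}, and the link between
graded matrices and triangular factors \cite{Ste01}, are well known in
numerical analysis.

{\noindent\bf Main Contributions:} We introduce \textbf{S}hifted
\textbf{P}ipelined \textbf{IN}version (SPIN).
(i) Over any field, it solves $k\leq n$ systems with distinct shifts and
unrelated right-hand sides exactly in $O(\cost)$ operations
(Theorem~\ref{thm:shifted}).
(ii) With small shifts it meets \eqref{eq:goal} for $k=n$ in $O(\cost)$
operations (Theorem~\ref{thm:inverse}). Thus approximate sparse inversion has
exponent $2$, whatever the value of $\omega$.
(iii) With graded shifts it solves a system with each leading principal
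submatrix at the same total cost (Theorem~\ref{thm:nested}). This yields the
triangular and orthogonal factorizations to any accuracy, and the rank profile
matrix of an integer matrix exactly (Section~\ref{sec:apps}).
(iv) We show that a linear scheme with so few products can be neither exact
nor robust (Lemma~\ref{lem:noexact} and Proposition~\ref{prop:tradeoff}).
We do not settle the complexity of \emph{exact} sparse inversion.

\section{Shifted Pipelined Inversion (SPIN) Algorithm}
\label{sec:spin}

Let $\mathbb{F}$ be a field, $\bG\in\mathbb{F}^{n\times n}$, $1\leq k\leq n$
and $L=n+k-2$. Consider shifts $z_j=z_1q^{j-1}$, $j=1,\dots,k$, where
$z_1,q\neq0$. We call them \emph{admissible} if they are distinct and none of
them is an eigenvalue of $\bG$. For admissible shifts, SPIN solves
\begin{equation}
(z_jI-\bG)x_j=b_j,\qquad j=1,\dots,k.
\label{eq:shifted}
\end{equation}

{\bf Initialization:} The right-hand sides are mixed into $L+1$ vectors
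\begin{equation}
c_t=\sum_{j=1}^k z_j^tb_j,\qquad t=0,\dots,L.
\label{eq:encode}
\end{equation}

These vectors drive a single recursion,
\begin{equation}
y_0=0,\qquad y_{t+1}=\bG y_t+c_t,\qquad t=0,\dots,L,
\label{eq:recursion}
\end{equation}
which takes $L$ products because $y_1=c_0$. We will see that $y_t$ is the sum
of $k$ geometric sequences, which carry the $k$ solutions, and one transient.
A scalar filter removes the transient, and a Vandermonde solve separates the
solutions. The steps are listed in Algorithm~\ref{alg:spin}. For a polynomial
$g$, we write $g_i$ for its coefficient of $z^i$.

\begin{algorithm}[t]
\caption{SPIN}
\label{alg:spin}
\begin{algorithmic}[1]
\Require Products with $\bG$, admissible shifts $z_1,\dots,z_k$, and vectors
$b_1,\dots,b_k$
\Ensure The solutions $x_1,\dots,x_k$ of \eqref{eq:shifted}
\State Compute $c_0,\dots,c_L$ from \eqref{eq:encode}. \Comment{Encode}
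\State Compute $y_0,\dots,y_{L+1}$ from \eqref{eq:recursion}.
\Comment{Run the recursion}
\State $P(z)\gets\prod_{j=1}^k(z-z_j)$ and $v\gets\sum_{i=0}^kP_iy_i$.
\Comment{Isolate the transient}
\State Find the monic polynomial $f$ of least degree with $f(\bG)v=0$.
\State $w_t\gets\sum_{i=0}^{\deg f}f_iy_{t+i}$ for $t=0,\dots,k-1$.
\Comment{Cancel the transient}
\State Solve $\sum_{j=1}^kz_j^tu_j=w_t$, $t=0,\dots,k-1$, for
$u_1,\dots,u_k$. \Comment{Decode}
\State \Return $u_j/f(z_j)$ for $j=1,\dots,k$.
\end{algorithmic}
\end{algorithm}

\subsection{Illustrative Example with $n=3$, $k=3$, $L=4$}

Suppose that $\bG$ has characteristic polynomial $z^3-1$. We use this
polynomial as the filter $f$ and skip lines 3 and 4. Since $\bG^3=I$, four
products give
\begin{align*}
y_1&=c_0, & y_2&=\bG c_0+c_1, & y_3&=\bG^2c_0+\bG c_1+c_2,\\
y_4&=y_1+\bG^2c_1+\bG c_2+c_3, & y_5&=y_2+\bG^2c_2+\bG c_3+c_4.
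\end{align*}
For $t=0,1,2$ the filter therefore returns
\[
w_t=y_{t+3}-y_t=\bG^2c_t+\bG c_{t+1}+c_{t+2}
=\sum_{j=1}^3z_j^t\,(\bG^2+z_j\bG+z_j^2I)b_j .
\]
Decoding recovers $u_j=(\bG^2+z_j\bG+z_j^2I)b_j$. The identity
$(zI-\bG)(\bG^2+z\bG+z^2I)=(z^3-1)I$ shows that $u_j/(z_j^3-1)=x_j$.

Forming the three vectors $u_j$ separately would take six products. In
general the counts are $n+k-2$ and $k(n-1)$. As the shifts tend to zero, $x_j$
tends to $-\bG^{-1}b_j$. The shifts cannot be set equal to zero, because the
Vandermonde system would then be singular.

\subsection{Discussion of the SPIN algorithm}

The following identity describes the recursion completely.

\begin{prop}
\label{prop:identity}
Let $x_1,\dots,x_k$ solve \eqref{eq:shifted}, and let $x_\star=\sum_jx_j$. For
every polynomial $g$ and every $t\geq0$ with $t+\deg g\leq L+1$,
\begin{equation}
\sum_ig_iy_{t+i}=\sum_{j=1}^kg(z_j)z_j^tx_j-\bG^tg(\bG)x_\star .
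\label{eq:identity}
\end{equation}
\end{prop}

\begin{proof}
By linearity in $g$, it suffices to show that
$y_t=\sum_jz_j^tx_j-\bG^tx_\star$. Both sides vanish for $t=0$. If the claim
holds for $t$, then $\bG x_j+b_j=z_jx_j$ gives
\[
y_{t+1}=\sum_jz_j^t(\bG x_j+b_j)-\bG^{t+1}x_\star
=\sum_jz_j^{t+1}x_j-\bG^{t+1}x_\star. \qedhere
\]
\end{proof}

\begin{theorem}[Exact shifted solves]
\label{thm:shifted}
Over any field and for any admissible shifts, SPIN returns the exact solutions
of \eqref{eq:shifted}. It is deterministic, and uses fewer than $3n+k$
products with $\bG$ and $O(n\Mul(n))$ further operations.
\end{theorem}

\begin{proof}
Taking $g=P$ and $t=0$ in \eqref{eq:identity} gives $v=-P(\bG)x_\star$. The
matrix $P(\bG)$ is invertible by admissibility, and it commutes with $f(\bG)$.
Hence $f(\bG)v=0$ implies $f(\bG)x_\star=0$. The polynomial $f$ divides the
characteristic polynomial of $\bG$, so $\deg f\leq n$ and $f(z_j)\neq0$ for
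all $j$. We may therefore take $g=f$ in \eqref{eq:identity} for $t\leq k-1$,
and obtain
\[
w_t=\sum_{j=1}^kz_j^t\,f(z_j)x_j .
\]
As the shifts are distinct, line 6 has the unique solution $u_j=f(z_j)x_j$.

Line 2 uses $n+k-2$ products and $O(n^2)$ additions. Lines 3 and 7 take
$O(n^2)$ operations. Lines 1, 5 and 6 act on each of the $n$ coordinates
separately, and take a bounded number of polynomial multiplications per
coordinate (Appendix, \S\ref{app:vandermonde}). Line 4 uses $2n-1$ products
and $O(n\Mul(n))$ further operations (Appendix, \S\ref{app:minpoly}).
\end{proof}

One may ask whether the shifts can be dispensed with. By a \emph{linear scheme
with $N$ products} we mean a procedure that applies $\bA$ to $N$ vectors in
turn, each a linear combination of $b_1,\dots,b_k$ and the earlier products,
and then outputs $k$ linear combinations of all these vectors. The scalar
coefficients may depend on $\bA$ in any way, but not on the $b_j$. For
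example, SPIN with $\bG=-\bA$ and with $f$ fixed to be the characteristic
polynomial of $\bG$ is a linear scheme with $n+k-2$ products. The next lemma
says that exact linear schemes gain nothing from having many right-hand sides.
Its proof is in the Appendix, \S\ref{app:lower}.

\begin{lemma}
\label{lem:noexact}
Let $\bA$ be a nonsingular real or complex matrix with $n$ distinct
eigenvalues. A linear scheme that returns $\bA^{-1}b_1,\dots,\bA^{-1}b_k$
exactly for all $b_1,\dots,b_k$ has $N\geq k(n-1)$.
\end{lemma}

\subsubsection{A small-shift construction that approximates the inverse}
Set
\begin{equation}
\bG=-\bA,\qquad z_j=2^{1-j}\delta,\qquad \delta=\frac{\epsilon}{2K}.
\label{eq:small}
\end{equation}

\begin{theorem}[Inversion]
\label{thm:inverse}
Let $\bA$ be a real or complex $n\times n$ matrix with $\norm{\bA^{-1}}\leq K$.
Let $k\leq n$ and $0<\epsilon\leq1$. With the choice \eqref{eq:small}, SPIN
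returns vectors that satisfy \eqref{eq:goal}, using fewer than $4n$ products
with $\bA$ and $O(n\Mul(n))$ further operations. In particular, $O(\cost)$
operations give a matrix $\hat\bX$ with
$\|\hat\bX-\bA^{-1}\|_F\leq\epsilon\|\bA^{-1}\|_F$.
\end{theorem}

\begin{proof}
The least singular value of $\bA+z_jI$ is at least $1/K-\delta\geq1/(2K)$.
Thus the shifts are admissible, and SPIN returns
$\hat x_j=(\bA+z_jI)^{-1}b_j$ at the cost stated in
Theorem~\ref{thm:shifted}. Moreover,
\[
\hat x_j-\bA^{-1}b_j=-z_j(\bA+z_jI)^{-1}\bA^{-1}b_j,
\]
and $z_j\norm{(\bA+z_jI)^{-1}}\leq2K\delta=\epsilon$. For the last claim, take
$b_j=e_j$ and sum the squared errors of the columns.
\end{proof}

\begin{remark}
The bound $K$ may be very crude, as it does not affect the operation count.
The value $(1+\norm{\bA}_F^2)^n/|\det\bA|$ is always valid, and for an integer
matrix the denominator can be dropped. For $k>n$, splitting the right-hand
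sides into groups of $n$ gives a total of $\tilde O(km)$ operations.
\end{remark}

\begin{remark}
Let $\delta$ and the nonzero entries of $\bA$ be indeterminates, and run SPIN
over the field that they generate. This fixes the outcome of every zero test.
What remains is a straight-line program of length $O(\cost)$ whose output is
$\bA^{-1}+O(\delta)$. Hence, for every sparsity pattern that admits a
nonsingular matrix, the border complexity of inversion is $\tilde O(nm)$. A
lower bound of $n^{2+\Omega(1)}$ for exact sparse inversion would need a
method that distinguishes exact from border complexity.
\end{remark}

\subsubsection{A graded-shift construction for nested systems}
After a diagonal scaling, the same shift can be negligible on some coordinates
and overwhelming on the others. This lets the matrix change from one system to
the next. Let $\bA_j$ denote the leading principal $j\times j$ submatrix of
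$\bA$, and let $J=\{n-k+1,\dots,n\}$.

\begin{theorem}[Nested systems]
\label{thm:nested}
Let $\bA$ be real or complex. Suppose that we are given $0<\epsilon\leq1$ and
bounds $\beta,K$ with $\norm{\bA}\leq\beta$ and $\norm{\bA_j^{-1}}\leq K$ for
all $j\in J$. For each $j\in J$, let $b_j$ be a vector of length $j$. Then
$O(\cost)$ operations suffice to compute, deterministically, vectors
$\hat x_j$ with
\[
\norm{\hat x_j-\bA_j^{-1}b_j}\leq\epsilon\norm{\bA_j^{-1}b_j},
\qquad j\in J.
\]
\end{theorem}

\begin{proof}
Dividing $\bA$ and the $b_j$ by $\beta$, and multiplying $K$ by $\beta$, we
may assume that $\beta=1$. Then $K\geq1$. Set
\[
\delta=\frac{\epsilon}{10K},\qquad
\bW=\diag(\delta^2,\delta^4,\dots,\delta^{2n}),\qquad
\bG=-\bW\bA,\qquad z_j=\delta^{2j+1}\quad(j\in J).
\]
The shifts are distinct and form a geometric progression. We have
$z_jI-\bG=\bW(\bA+z_j\bW^{-1})$, and the $i$-th diagonal entry of
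$z_j\bW^{-1}$ is $\delta^{2(j-i)+1}$. Partitioning after the $j$-th row and
column gives
\[
\bA+z_j\bW^{-1}=
\begin{bmatrix}\bA_j+\Delta'&\bA_{12}\\ \bA_{21}&\bA_{22}+\Delta''\end{bmatrix},
\]
where $\Delta'$ is diagonal with entries in $(0,\delta]$, and $\Delta''$ is
diagonal with entries at least $1/\delta$. (For $j=n$ the second block is
empty.) Thus
$\norm{(\bA_{22}+\Delta'')^{-1}}\leq(\delta^{-1}-1)^{-1}\leq2\delta$. The
Schur complement of this block is $\bA_j+\bE$, where
\[
\bE=\Delta'-\bA_{12}(\bA_{22}+\Delta'')^{-1}\bA_{21},\qquad
\norm{\bA_j^{-1}\bE}\leq3K\delta=\frac{3\epsilon}{10}.
\]
In particular the Schur complement is nonsingular, so the shifts are
admissible.

Pad each $b_j$ with zeros to length $n$, multiply it by $\bW$, and run SPIN on
these right-hand sides. Let $\hat x_j$ consist of the first $j$ coordinates of
the solution for the shift $z_j$. By block elimination,
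\[
\hat x_j=(\bA_j+\bE)^{-1}b_j=(I+\bA_j^{-1}\bE)^{-1}\bA_j^{-1}b_j.
\]
Its relative error is at most $(3\epsilon/10)/(1-3/10)<\epsilon$. A product
with $\bG$ costs $O(m)$ operations, so Theorem~\ref{thm:shifted} gives the
stated count.
\end{proof}

\subsection{Trade-off between the number of products and sensitivity}

The Vandermonde system in line 6 becomes singular as $\delta\to0$, so SPIN
requires high working precision. The next result shows that every linear
scheme with few products is highly sensitive, even on an orthogonal matrix.
Write $\bB=[b_1\cdots b_k]$, and let $\hat\bX$ be the matrix of outputs. The
proof is in the Appendix, \S\ref{app:lower}.

\begin{prop}
\label{prop:tradeoff}
Let $\bA$ be the $n\times n$ cyclic shift, $0<\epsilon<1$ and $0<\rho\leq1$.
Fix the coefficients of a linear scheme with $N$ products. Suppose that, when
it is run with $\bA'=(1+\theta)\bA$ for any $\theta\in[0,\rho]$, its output
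satisfies $\|\bB-\bA'\hat\bX\|_F\leq\epsilon\norm{\bB}_F$ for all $\bB$. Then
\[
\rho\leq6\,\epsilon^{kn/(N+k)}.
\]
\end{prop}

For $k=n$ and $N=O(n)$, the tolerance $\rho$ is thus at most
$6\epsilon^{\Omega(n)}$. The required precision is nevertheless polynomial, as
the following lemma shows (Appendix, \S\ref{app:bits}).

\begin{lemma}
\label{lem:bits}
Let $\mathbb{F}=\mathbb{Q}$, and let $\bG$ be given by a bounded number of sums
and products of explicit matrices. Then every number that occurs in SPIN has
bit length polynomial in $n$ and in the total bit length of these matrices,
the $b_j$, $z_1$ and $q$.
\end{lemma}

\section{Applications}
\label{sec:apps}

{\bf Triangular and orthogonal factors:} If every $\bA_j$ is nonsingular, then
$\bA=\bL\bD\bU$ for a unique unit lower triangular $\bL$, unit upper
triangular $\bU$ and $\bD=\diag(d_1,\dots,d_n)$.

\begin{cor}
\label{cor:factor}
Let $\bA$ be real, and let $\beta,K$ be as in Theorem~\ref{thm:nested} with
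$k=n$. All entries of $\bL,\bD,\bU,\bL^{-1}$ and $\bU^{-1}$ can be computed to
any prescribed accuracy in $O(\cost)$ operations. With $n$ square roots in
addition, the same holds for the Cholesky factor of a positive definite $\bA$
and for the QR factors of any nonsingular $\bA$; in these two cases bounds on
$\norm{\bA}$ and $\norm{\bA^{-1}}$ suffice.
\end{cor}

\begin{proof}
Scale so that $\beta=1$. Let $\bX$ be the upper triangular matrix whose $j$-th
column is $\bA_j^{-1}e_j$, padded with zeros. Define $\bX'$ in the same way
from $\bA^T$. Since $\bA_j=\bL_j\bD_j\bU_j$ and $\bL_j^{-1}e_j=e_j$, we have
$\bX=\bU^{-1}\bD^{-1}$, and likewise $\bX'=\bL^{-T}\bD^{-1}$. Therefore
\begin{equation}
d_j=1/\bX_{jj},\quad \bL=\bA\bX,\quad \bU^T=\bA^T\bX',\quad
\bU^{-1}=\bX\bD,\quad \bL^{-T}=\bX'\bD.
\label{eq:factors}
\end{equation}
Apply Theorem~\ref{thm:nested} to $\bA$ and $\bA^T$ with accuracy
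$\eta\leq1/(4K^2)$, and evaluate \eqref{eq:factors} with $O(nm)$ more
operations.

The columns of $\bX$ and $\bX'$ have norm at most $K$ and error at most
$\eta K$. The pivot $d_j$ is the Schur complement of $\bA_{j-1}$ in $\bA_j$,
so $1/K\leq|d_j|\leq1+K\leq2K$. Hence the error in $\bX_{jj}$ is at most
$|\bX_{jj}|/2$, and the error in $d_j$ is at most $8\eta K^3$. It follows that
every entry in \eqref{eq:factors} has error at most $12\eta K^4$. We can make
$\eta$ as small as we wish at no cost.

The Cholesky factor is $\bL\bD^{1/2}$. For QR, factor
$\bA^T\bA=\bU^T\bD\bU$, and take $\mathbf{R}=\bD^{1/2}\bU$ and
$\mathbf{Q}=\bA\bU^{-1}\bD^{-1/2}$. In both cases the matrix being factored is
positive definite, so the norm of its inverse bounds the norms of the inverses
of its leading submatrices. The pivots lie in $[1/K,2K]$, so the errors are
again at most $\eta$ times a fixed polynomial in $n$ and $K$.
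\end{proof}

{\bf Singular matrices:} Let $\bA$ be real, and let $K\geq\norm{\bA^+}$, where
$\bA^+$ is the pseudoinverse. Run SPIN with $\bG=-\bA^T\bA$, right-hand sides
$\bA^Tb_j$, and shifts $z_j=2^{1-j}\epsilon/K^2$. These are admissible because
they are positive. In the singular value decomposition, the output replaces
each reciprocal $1/\sigma$ of a nonzero singular value by
$\sigma/(\sigma^2+z_j)$, a relative change of at most
$z_j/\sigma^2\leq\epsilon$. Taking $b_j=e_j$ or $b_j=\bA e_j$, we obtain
$\bA^+$ and the projector $I-\bA^+\bA$ onto the kernel to any accuracy in
$O(\cost)$ operations.

{\bf Rank profiles and persistent homology:} Let $\bA$ be an integer
$n\times n$ matrix with at most $m$ nonzeros and with columns $a_1,\dots,a_n$.
It may be singular. Let $\ell_j$ be the least $\ell\in\{0,\dots,n\}$ such that
some vector of $a_j+\operatorname{span}_{\mathbb{Q}}(a_1,\dots,a_{j-1})$
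vanishes in all coordinates greater than $\ell$. Let $r(i,j)$ be the rank of
the submatrix with rows $i,\dots,n$ and columns $1,\dots,j$. By the definition
of $\ell_j$,
\begin{equation}
r(i,j)-r(i,j-1)=1\quad\Longleftrightarrow\quad \ell_j\geq i.
\label{eq:ranks}
\end{equation}
The pairs $(\ell_j,j)$ with $\ell_j>0$ thus determine all these ranks. Up to
reversing the order of the rows, they are the nonzero positions of the rank
profile matrix \cite{DPS15}.

Suppose that $\bA$ is the boundary matrix of a filtration that adds one
simplex at a time. The pairing lemma \cite{CEM06} states that $(i,j)$ is a
persistence pair if and only if
\[
r(i,j)-r(i,j-1)-r(i+1,j)+r(i+1,j-1)=1.
\]
By \eqref{eq:ranks}, this is equivalent to $i=\ell_j$. So the $\ell_j$ also
give the barcode with rational coefficients.

We read the $\ell_j$ off the pivots of a weighted Gram matrix. Set
\[
H=(1+\norm{\bA}_F^2)^n,\quad \gamma=2n^3H^4,\quad \tau=4\gamma,\quad
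\Omega=\diag(\tau,\tau^2,\dots,\tau^n),\quad \bS=I+\bA^T\Omega^2\bA .
\]
The next lemma is proved in the Appendix, \S\ref{app:pivots}.

\begin{lemma}
\label{lem:pivots}
The pivots $d_j=1/(\bS_j^{-1})_{jj}$ of $\bS$ satisfy
$\gamma^{-1}\tau^{2\ell_j}\leq d_j\leq\gamma\tau^{2\ell_j}$.
\end{lemma}

\begin{theorem}[Exact rank profile]
\label{thm:profile}
The integers $\ell_1,\dots,\ell_n$ can be computed exactly and
deterministically with $O(\cost)$ arithmetic operations and comparisons on
rational numbers of polynomial bit length. In particular, the barcode over
$\mathbb{Q}$ of a filtered simplicial complex with $n$ simplices can be
computed with $O(n^2\log n\log\log n)$ such operations.
\end{theorem}

\begin{proof}
A product with $\bS$ costs $O(m)$ operations. We have
$\norm{\bS}\leq\beta:=\tau^{2n}H$, and $\norm{\bS_j^{-1}}\leq1$ because
$\bS\succeq I$. Apply Theorem~\ref{thm:nested} to $\bS$ with $k=n$, $b_j=e_j$
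and $\epsilon=1/(2\beta)$. The vector $\bS_j^{-1}e_j$ has norm at most $1$,
and its last coordinate is $1/d_j\geq1/\beta$. This coordinate is therefore
obtained with relative error at most $1/2$. The reciprocal $\hat d_j$ of the
computed value lies in $[2d_j/3,\,2d_j]$, and Lemma~\ref{lem:pivots} gives
\[
\tau^{2\ell_j-1}<\hat d_j<\tau^{2\ell_j+1}.
\]
Comparing $\hat d_j$ with the odd powers of $\tau$ identifies $\ell_j$, at a
total cost of $O(n^2)$. All parameters handed to SPIN have polynomial bit
length, so Lemma~\ref{lem:bits} applies.

Finally, a simplex with $s$ vertices has $2^s-1$ nonempty faces. Each column
of a boundary matrix thus has $O(\log n)$ nonzeros, and $m=O(n\log n)$.
\end{proof}

\section{Conclusions and Future Work}

If an arbitrarily small error is tolerated, then inverting or factoring a
sparse matrix takes, up to logarithmic factors, no more arithmetic than one
full run of conjugate gradients. For rank profiles and barcodes over
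$\mathbb{Q}$ the error can be removed altogether. Two questions remain open:
whether the inverse can be computed exactly in $n^{2+o(1)}$ operations, in
particular over finite fields, and whether a well-conditioned sparse matrix
can be inverted numerically in $n^{2+o(1)}$ bit operations when the condition
number is only polynomially bounded. Lemma~\ref{lem:noexact} and
Proposition~\ref{prop:tradeoff} indicate that either would require going
beyond linear schemes.

\section{Appendix}

\subsection{Cost of encoding, filtering and decoding}
\label{app:vandermonde}

The facts in this subsection are standard; see, e.g., \cite{BS05}. Fix one of
the $n$ coordinates, so that all vectors become scalars. The identity
$it=\binom{i+t}{2}-\binom{i}{2}-\binom{t}{2}$ gives
\begin{equation}
\sum_i q^{it}\alpha_i
=q^{-\binom{t}{2}}\sum_i q^{\binom{i+t}{2}}
\Bigl(q^{-\binom{i}{2}}\alpha_i\Bigr).
\label{eq:chirp}
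\end{equation}
When $i$ and $t$ range over $O(n)$ consecutive values starting at $0$, all
these sums are obtained from one polynomial multiplication and $O(n)$ further
operations. Line 1 has this form, since $c_t=z_1^t\sum_jq^{(j-1)t}b_j$. Line 5
is one polynomial multiplication.

For line 6, expand in powers of $1/z$:
\[
\sum_{j=1}^k\frac{u_j}{z-z_j}=\sum_{t=0}^{k-1}w_tz^{-t-1}+O(z^{-k-1}).
\]
Multiplying by $P$, which has degree $k$, shows that
$h(z)=\sum_ju_jP(z)/(z-z_j)$ is the polynomial part of
$P(z)\sum_{t<k}w_tz^{-t-1}$. One multiplication therefore gives $h$. The
values $h(z_j)=\sum_iq^{i(j-1)}(h_iz_1^i)$ are of the form \eqref{eq:chirp},
and $u_j=h(z_j)/P'(z_j)$. The numbers $P'(z_j)$ are shared by all coordinates
and are computed once, in $O(k^2)$ operations.

\subsection{Computing the filter $f$}
\label{app:minpoly}

We follow the deterministic method of Wiedemann \cite{Wie86}. It uses the
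Euclidean form of the Berlekamp--Massey algorithm \cite[Ch.~5 and 12]{GG13}.
Suppose that a scalar sequence $(s_t)_{t\geq0}$ has a minimal polynomial $g$
of degree at most $e$. Run the extended Euclidean algorithm on $z^{2e}$ and
$\sum_{t<2e}s_tz^{2e-1-t}$, and stop at the first remainder of degree less
than $e$. Then the cofactor of the second polynomial is a nonzero scalar
multiple of $g$. (For the zero sequence, $g=1$.) The degrees of the quotients
add up to $\deg g$, so with classical division the cost is $O(e(1+\deg g))$.

Let $f^\ast$ be the polynomial sought in line 4. Compute $\bG^tv$ for $t<2n$,
using $2n-1$ products. Start with $f=1$. For $r=1,\dots,n$, as long as
$e=n-\deg f$ is positive, do the following.
\begin{enumerate}
\item Let $s_t$ be the $r$-th coordinate of $\bG^tf(\bG)v$. Compute
$s_0,\dots,s_{2e-1}$ from the stored vectors by one polynomial multiplication.
This is possible because $2e-1+\deg f<2n$.
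\item Find the minimal polynomial $g$ of $(s_t)$, and replace $f$ by $fg$.
\end{enumerate}

We claim that $f$ divides $f^\ast$ throughout. If this holds before step $r$,
then $f^\ast/f$ annihilates $(s_t)$ and has degree at most $e$. Hence $g$ is
found correctly and divides $f^\ast/f$, which proves the claim. After step
$r$, the first $r$ coordinates of $\bG^tf(\bG)v$ vanish for all $t\geq0$. On
termination, either $f(\bG)v=0$ or $\deg f=n$, and in both cases $f=f^\ast$.

The degrees of the polynomials $g$ add up to at most $n$. The Euclidean steps
and the updates of $f$ thus cost $O(n^2)$ in total, and the remaining work is
$O(n\Mul(n))$.

\subsection{Proofs of Lemma~\ref{lem:noexact} and
Proposition~\ref{prop:tradeoff}}
\label{app:lower}

The output of a linear scheme is linear in $\bB$. For a real scheme, splitting
$\bB$ into real and imaginary parts shows that the hypotheses extend to
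complex $\bB$. We therefore work over $\mathbb{C}$.

Let the columns of $\bY$ be the $N$ products. There are coefficient matrices
$\bC_0,\dots,\bC_3$, with $\bC_3$ strictly upper triangular, such that
\[
\bY=\bA(\bB\bC_1+\bY\bC_3),\qquad \hat\bX=\bB\bC_0+\bY\bC_2 .
\]
If all columns of $\bB$ are multiples of one eigenvector of $\bA$ with
eigenvalue $\lambda$, then $\bY=\lambda\bB\bC_1(I-\lambda\bC_3)^{-1}$.
Consequently,
\begin{equation}
\bB-\bA\hat\bX=\bB\,\Gamma(\lambda),\qquad
\Gamma(\lambda)=I_k-\lambda\bC_0-\lambda^2\bC_1(I_N-\lambda\bC_3)^{-1}\bC_2 .
\label{eq:transfer}
\end{equation}
The entries of $\Gamma$ are polynomials in $\lambda$, because $\bC_3$ is
nilpotent. Since $\det(I_N-\lambda\bC_3)=1$, the Schur complement formula
gives
\[
\phi(\lambda):=\det\Gamma(\lambda)
=\det\begin{bmatrix}I_k-\lambda\bC_0&\lambda\bC_1\\
\lambda\bC_2&I_N-\lambda\bC_3\end{bmatrix}.
\]
Thus $\deg\phi\leq N+k$ and $\phi(0)=1$.

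If the scheme is exact, then \eqref{eq:transfer} shows that the $k\times k$
matrix $\Gamma$ vanishes at each of the $n$ eigenvalues of $\bA$. Each of them
is then a zero of $\phi$ of multiplicity at least $k$. Hence $nk\leq N+k$,
which proves Lemma~\ref{lem:noexact}.

In Proposition~\ref{prop:tradeoff}, the eigenvalues of $\bA'$ are the numbers
$\lambda=(1+\theta)\zeta$ with $\zeta^n=1$. At each of them,
\eqref{eq:transfer} gives $\norm{\Gamma(\lambda)}\leq\epsilon$, and so
$|\phi(\lambda)|\leq\epsilon^k$. Define the polynomial $\psi$ by
\[
\psi(\lambda^n)=\frac1n\sum_{\zeta^n=1}\phi(\zeta\lambda).
\]
Its degree $d$ is at most $(N+k)/n$. Also $\psi(0)=1$, and
$|\psi|\leq\epsilon^k$ on $[1,(1+\rho)^n]\supseteq[1,1+\rho]$. By Chebyshev's
extremal inequality, a polynomial of degree $d$ that is bounded by $1$ on
$[-1,1]$ is bounded by $(2|x|)^d$ at every real $x$ with $|x|\geq1$. The
increasing affine map from $[1,1+\rho]$ onto $[-1,1]$ sends $0$ to
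$-(1+2/\rho)$. Therefore
\[
1=\psi(0)\leq\epsilon^k(2+4/\rho)^d\leq\epsilon^k(6/\rho)^{(N+k)/n},
\]
which rearranges to the stated bound.

\subsection{Proof of Lemma~\ref{lem:bits}}
\label{app:bits}

Call a rational number \emph{short} if its bit length is polynomial in the
sense of the lemma. Consider the entries of $c_t$, $y_t$, $v$ and $\bG^tv$,
the coefficients of $P$, the values $P'(z_j)$, the powers of $q$ in
\eqref{eq:chirp}, and the partial sums formed in products with $\bG$. Each is
an integer polynomial in the inputs and $1/q$, of degree $O(n^2)$, whose
coefficients have absolute sum $2^{O(n\log n)}$. All of them are therefore
short.

Every value taken by $f$ in \S\ref{app:minpoly} is a monic divisor of the
characteristic polynomial of $\bG$. Let $\nu$ be a short positive integer such
that $\nu\bG$ is an integer matrix. By Gauss's lemma, $\nu^{\deg f}f(z/\nu)$
has integer coefficients, and its roots have modulus at most $\norm{\nu\bG}$.
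So the coefficients of $f$ are short, and so are the numbers formed in
evaluating $f(z_j)$.

Every other number arises from the ones above through a bounded number of
scalings, polynomial multiplications and runs of the Euclidean algorithm. The
multiplication algorithm of \cite{CK91} is an arithmetic circuit of depth
$O(\log n)$, so it increases bit lengths by at most a polynomial factor. We
run the extended Euclidean algorithm with monic remainders, in which case all
its coefficients have polynomial length by the subresultant bounds
\cite[Ch.~6]{GG13}.

\subsection{Proof of Lemma~\ref{lem:pivots}}
\label{app:pivots}

By Hadamard's inequality, every minor of $\bA$, including every entry, has
absolute value at most $H$. Write $\ell=\ell_j$. Since $\bS_j$ is positive
definite,
\begin{equation}
d_j=\min\bigl\{\norm{c}^2+\norm{\Omega\bA c}^2:\ c\in\mathbb{R}^n,\ c_j=1,\
c_i=0\text{ for }i>j\bigr\}.
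\label{eq:variational}
\end{equation}

\emph{Upper bound.} By the definition of $\ell_j$, the equations
$(\bA c)_i=0$ for $i>\ell$ have a solution $c$ that is feasible in
\eqref{eq:variational}. Choose a basic solution. By Cramer's rule, each of its
nonzero entries $c_i$ with $i<j$ is, up to sign, a minor of $\bA$ divided by a
nonzero integer. Thus $|c_i|\leq H$ and $|(\bA c)_i|\leq nH^2$ for all $i$. As
$\bA c$ vanishes beyond coordinate $\ell$,
\[
d_j\leq nH^2+n^3H^4\tau^{2\ell}\leq\gamma\tau^{2\ell}.
\]

\emph{Lower bound.} If $\ell=0$, then $d_j\geq c_j^2=1$ suffices. Let
$\ell\geq1$, and restrict all columns of $\bA$ to the rows $\ell,\dots,n$. The
$j$-th restricted column is not in the span of the earlier ones. Take a basis
of that span from among the earlier columns, append the $j$-th column, and
choose rows so that the resulting square minor is nonzero. Let
$p\in\mathbb{Z}^n$ contain the cofactors of the last column of this minor in
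the chosen rows, and zeros elsewhere.

Then $p$ is supported on $\{\ell,\dots,n\}$, and its entries are at most $H$
in absolute value. Moreover, $p^Ta_i=0$ for $i<j$, while $p^Ta_j$ is a nonzero
integer. Every feasible $c$ in \eqref{eq:variational} therefore satisfies
\[
1\leq|p^T\bA c|\leq\norm{\Omega^{-1}p}\,\norm{\Omega\bA c}
\leq\sqrt n\,H\tau^{-\ell}\norm{\Omega\bA c}.
\]
It follows that $d_j\geq\tau^{2\ell}/(nH^2)\geq\gamma^{-1}\tau^{2\ell}$.

\end{document}
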